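\documentclass[oneside]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsthm,amssymb}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\re}{\mathrm{Re}}

\begin{document}

\title[Singular projections of algebraic self-similar measures]
{Singular projections of algebraic self-similar measures require
Pisot or Salem numbers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Using a complex Pisot number, Rapaport constructed a planar homogeneous
self-similar measure, with dense rotations and dimension above $1$, which has
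singular projections and violates dimension conservation. We prove a converse.
If the contraction is algebraic and its reciprocal is not a complex Pisot or
Salem number, then every projection of such a measure is absolutely continuous,
and under strong separation dimension is conserved in every direction. The same
holds for all algebraic contractions when the translations are algebraic and
cannot be moved into the field of the contraction. The main tool is a
substitute for power Fourier decay: modulo an integrable function, the
projected measures have Fourier decay $\exp(-(\log|\xi|)^{1-c})$ for every
$c>0$.
\end{abstract}

\maketitle

\section{Introduction and statement of results}

Fix $\lambda\in\C$ with $0<|\lambda|<1$, and write $\theta=\lambda^{-1}$ and
$r=|\lambda|$. Let
\[
\Phi=\{\varphi_i(z)=\lambda z+a_i\}_{i\in\mathcal A}
\]
be a homogeneous IFS consisting of at least two distinct maps, and let
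$\mu=\sum_i p_i\cdot\varphi_i\mu$ be a self-similar measure with positive
weights. For $u$ in the unit circle $S$ set $P_uz=\re(\overline uz)$, and let
$\{\mu_{u,x}\}_{x\in\C}$ be the disintegration of $\mu$ along the fibres of
$P_u$. We are interested in the case $\arg\lambda\notin\pi\Q$ and
$\dim\mu>1$, and in the two sets of exceptional directions
\begin{align*}
E&=\{u\in S\::\:P_u\mu\text{ is singular}\},\\
F&=\{u\in S\::\:\mu\text{ is not dimension conserving for }P_u\}.
\end{align*}
Here dimension conservation means that
$\dim\mu=\dim P_u\mu+\dim\mu_{u,x}$ for $\mu$-a.e.\ $x$.

For the dimension of projections there are no exceptional directions. This is
due to Peres and Shmerkin \cite{PS} for sets, and to Hochman and Shmerkin
\cite{HS} and Falconer and Jin \cite{FJ} for measures. Under the strong
separation condition (SSC), Shmerkin and Solomyak \cite{SS} proved that
$\dim_HE=0$. Rapaport \cite{R1} then found an example in which $E$ and $F$ are
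both residual. In it $\theta$ is a complex Pisot number and the translations
lie in $\Z[\theta]$. This raises the question of whether such arithmetic is
necessary.

Later Rapaport \cite{R2} showed, under the SSC, that $E=F=\emptyset$ when
$\lambda$ avoids a set of Hausdorff dimension zero. That set is defined through
power Fourier decay, and the theorem gives no way of testing a given $\lambda$.
Even on the line, power decay has been verified only for very special algebraic
ratios \cite{DFW}; for general algebraic ratios the published rates are
logarithmic \cite{BS,VY}. Recently Jin and Sahlsten excluded exceptional
directions for systems with dense rotations in $\R^d$, $d\ge3$ \cite{JS1}, and
for planar systems whose angles satisfy a strong simultaneous Diophantine
condition \cite{JS2}, in both cases under energy assumptions. The planar
condition requires at least three different angles, so it never holds for a
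homogeneous IFS.

We show that for algebraic $\lambda$ the arithmetic is necessary. Call
$\theta$ a \emph{Pisot--Salem number} if it is an algebraic integer whose Galois
conjugates, other than $\theta$ and $\overline\theta$, have modulus at most $1$.
A non-real such number is a complex Pisot number if these moduli are all less
than $1$, and a complex Salem number otherwise.

\begin{defn}
We say that $\Phi$ satisfies (H) if $\lambda$ is algebraic and at least one of
the following holds.
\begin{itemize}
\item[(H1)] $\theta$ is not a Pisot--Salem number.
\item[(H2)] Some ratio $\tau=(a_k-a_i)/(a_j-a_i)$ is algebraic and does not
belong to $\Q(\theta)$.
\end{itemize}
\end{defn}

Note that (H1) places no restriction on the translations. Our main result is
the following.

\begin{thm}\label{T:main}
Suppose that $\Phi$ satisfies \textup{(H)}, $\arg\lambda\notin\pi\Q$ and
$\dim\mu>1$.
\begin{enumerate}
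\item $P_u\mu$ is absolutely continuous for every $u\in S$, and its density
$f_u$ satisfies $\sup_u\|f_u\|_q<\infty$ for some $q>1$.
\item If the SSC holds then, for every $u\in S$, the measure $\mu_{u,x}$ has
exact dimension $\dim\mu-1$ for $\mu$-a.e.\ $x$. In particular $F=\emptyset$.
\end{enumerate}
\end{thm}

For instance, (H1) holds for $\lambda=2/(4+3i)$. Condition (H2) holds for the
rotating Sierpi\'nski gasket $\{z/(2+i)+e^{2\pi ik/3}\}_{k=0}^2$, which has the
SSC and dimension $\log9/\log5$, although $2+i$ is a complex Pisot number.
Together with the argument of \cite{R1}, the theorem gives an exact criterion
away from Salem numbers.

\begin{cor}\label{C:iff}
Let $\lambda$ and the $a_i$ be algebraic, with $\arg\lambda\notin\pi\Q$ and
$\theta$ not a complex Salem number. Assume the SSC, and that the attractor has
dimension greater than $1$. The following are equivalent.
\begin{enumerate}
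\item There are weights for which $\dim\mu>1$ and $E\cup F\ne\emptyset$.
\item $\theta$ is a complex Pisot number and all the ratios
$(a_k-a_i)/(a_j-a_i)$ belong to $\Q(\theta)$.
\end{enumerate}
\end{cor}

For self-similar sets the corresponding question is asked in Section 4 of
\cite{BFVZ}. Here no separation is needed, and many non-homogeneous systems are
covered.

\begin{cor}\label{C:sets}
Let $K$ be the attractor of $\{\lambda_iz+a_i\}_{i\in\mathcal A}$, with
$\dim_HK>1$ and $\arg\lambda_i\notin\pi\Q$ for some $i$. Assume that either
\begin{itemize}
\item[(a)] the IFS is homogeneous and satisfies \textup{(H)}, or
\item[(b)] the $\lambda_i$ are algebraic and no finite product of their
reciprocals is a Pisot--Salem number.
\end{itemize}
Then the lengths of the sets $P_uK$ are bounded away from $0$. Moreover, for
every $u\in S$,
\[
\dim_H(K\cap P_u^{-1}\{y\})=\dim_HK-1\quad\text{for Lebesgue a.e. }y\in P_uK.
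\]
\end{cor}

Condition (b) holds, for example, when some prime ideal divides the numerators
of all the $\lambda_i$.

We do not prove power Fourier decay. Instead we prove that almost power decay
holds after an integrable function has been removed. No assumption on dimension
is needed, and the result is also valid on the line.

\begin{thm}\label{T:fourier}
Suppose that $\Phi$ satisfies \textup{(H)}. Let $\nu=P_u\mu$, where either
$\lambda\notin\R$ and $u\in S$, or $\lambda$ and the $a_i$ are real and $u=1$.
Then for every $c\in(0,1)$ there exists $g\in L^1(\R)$ such that
\[
|\widehat\nu(\xi)-\widehat g(\xi)|\le\exp\left(-(\log|\xi|)^{1-c}\right)
\quad\text{for all sufficiently large }|\xi|.
\]
\end{thm}

Our method does not decide whether $E$ and $F$ can be nonempty when $\theta$ is
a complex Salem number and (H2) fails, or when $\lambda$ is transcendental and
lies in the exceptional set of \cite{R2}. On the line, quartic Salem numbers
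were recently shown to give singular Bernoulli convolutions \cite{O}.

Let us describe the proof. As in the Erd\H os--Kahane argument (see \cite{PSS}),
a frequency is encoded by a string of $N$ digits, and the Fourier transform is
exponentially small in the number $k$ of nonzero digits. The usual count of such
frequencies is $\binom NkC^k$, which overwhelms this decay. Our main new step,
Proposition \ref{P:count}, replaces it by $e^{o(k)}$ in the whole range
$k\le N^{1-c}$. The arithmetic input is the Subspace Theorem, which only applies
to strings whose nonzero digits lie in a few short intervals. We manufacture
such strings as differences of random sums of shifted frequencies.

In Section \ref{S2} the results above are deduced from two propositions. These
are proven in Sections \ref{S3} and \ref{S4}. The counting estimate, on which
the second of them rests, is proven in Section \ref{S5}.

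\section{Derivation of the results}\label{S2}

We write $\widehat\nu(\xi)=\int e^{2\pi i\langle x,\xi\rangle}d\nu(x)$. The
letter $C$ denotes constants which may change from line to line and never depend
on $u$ or on the scale. The measure $\mu$ is the law of
$\sum_{n\ge0}\lambda^nX_n$, where the $X_n$ are independent and equal to $a_i$
with probability $p_i$. For $u\in S$ set $u_n=(\overline\lambda/r)^nu$, so that
\begin{equation}\label{E:rot}
P_u\varphi_w(z)=P_u\varphi_w(0)+r^nP_{u_n}z\quad\text{for }w\in\mathcal A^n.
\end{equation}
Fix a real even Schwartz function $W$ with
$1_{[-1,1]}\le\widehat W\le1_{[-2,2]}$. Put $W_j(x)=2^jW(2^jx)$ and
$\psi_j=\widehat{W_j}-\widehat{W_{j-1}}$, which is supported in
$2^{j-1}\le|\xi|\le2^{j+1}$.

The first proposition is a quantitative form of the equality $\dim P_u\mu=1$.

\begin{prop}\label{P:entropy}
Let $\lambda$ be algebraic with $\arg\lambda\notin\pi\Q$, and let $\dim\mu>1$.
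There exists $c\in(0,1)$ such that for all $u\in S$ and $j\ge1$ we can write
$P_u\mu=\sigma'+\sigma''$, where $\sigma',\sigma''$ are positive measures,
$\sigma''(\R)\le Cj^{-c}$, and $\sigma'(I)\le C2^{-j}\exp(j^{1-c})$ for every
interval $I$ of length $2^{-j}$.
\end{prop}

\begin{prop}\label{P:fourier}
Let $\nu$ be as in Theorem \ref{T:fourier} and let $c\in(0,1)$. There exists
$j_0$, independent of $u$, such that for each $j\ge j_0$ there is
$g_j\in L^1(\R)$ with
\[
\|g_j\|_1\le j^{-2}\quad\text{and}\quad
|\psi_j\widehat\nu-\widehat{g_j}|\le|\psi_j|\exp(-j^{1-c}).
\]
\end{prop}

Theorem \ref{T:fourier} follows at once by taking $g=\sum_{j\ge j_0}g_j$.

\begin{proof}[Proof of Theorem \ref{T:main}]
\emph{Absolute continuity.} We split $\mu$ as in Shmerkin's paper \cite{S}. For
a prime $m$ let $\mu_1$ and $\mu_2$ be the laws of $\sum_{m\nmid n}\lambda^nX_n$
and $\sum_{m\mid n}\lambda^nX_n$. Both are homogeneous self-similar measures
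with ratio $\lambda^m$, and $\mu=\mu_1*\mu_2$. The support of $\mu_2$ has upper
box dimension $O(1/m)$, so $\dim\mu_1\ge\dim\mu-O(1/m)>1$ for large $m$.

For large prime $m$ the IFS $\{\lambda^mz+a_i\}$ satisfies (H). This is clear if
(H2) holds or if $\theta$ is not an algebraic integer. Otherwise $\theta$ has a
conjugate $\theta'\notin\{\theta,\overline\theta\}$ with $|\theta'|>1$, and
$(\theta')^m\notin\{\theta^m,\overline\theta{}^m\}$ for all but finitely many
primes $m$. Fix a large prime $m$.

Let $c$ be given by Proposition \ref{P:entropy} for $\mu_1$, and apply
Proposition \ref{P:fourier} to $\mu_2$ with $c/2$. For large $j$ we obtain
\[
P_u\mu_2*(W_{2j}-W_j)=g+h,\qquad\|g\|_1\le j^{-1},\qquad\|h\|_1\le C,
\]
where $\widehat h$ is supported in $|\xi|\le2^{2j+1}$ and
$|\widehat h|\le C\exp(-j^{1-c/2})$. Write $P_u\mu_1=\sigma'+\sigma''$ as in
Proposition \ref{P:entropy}, with $2j$ in place of $j$. The bound on the mass of
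intervals gives
$\int_{|\xi|\le2^{2j+1}}|\widehat{\sigma'}|^2\le C\exp((2j)^{1-c})$. Hence
\[
\|P_u\mu_1*g\|_1\le j^{-1},\qquad\|\sigma''*h\|_1\le Cj^{-c},\qquad
\|\sigma'*h\|_2\le Cj^{-1}.
\]
These three functions add up to $P_u\mu*(W_{2j}-W_j)$, whose $L^1$ norm outside
a fixed bounded interval is $O(2^{-j})$. Therefore
$\|P_u\mu*(W_{2j}-W_j)\|_1\le Cj^{-c}$. Summing along $j,2j,4j,\dots$ shows that
$P_u\mu$ has a density $f_u$, with $\|f_u-f_u*W_j\|_1\le Cj^{-c}$. Since
$\|f_u*W_j\|_\infty\le C2^j$,
\[
\omega(\delta):=\sup\{P_u\mu(A)\::\:u\in S,\ |A|\le\delta\}\to0
\quad\text{as }\delta\to0.
\]

\emph{Higher integrability.} This is the classical argument for reverse
H\"older inequalities \cite{CF}; for $L^p$ densities of self-similar measures
see also \cite{KK}. Write $\nu=P_u\mu$. Let $I$ be an interval with $|I|\le1$
and let $A\subset I$. Decompose $\mu$ into cylinder measures of the first level
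at which the diameters are at most $|I|$. By (\ref{E:rot}),
\begin{equation}\label{E:Ainf}
\nu(A)\le\omega(C|A|/|I|)\cdot\nu(3I).
\end{equation}
Let $Q\ge2$ be large, and for $k\ge1$ let $\Omega_k$ be the union of the open
intervals $J$ with $\nu(J)>Q^k|J|$. A component $I$ of $\Omega_k$ satisfies
$Q^k|I|\le2\nu(I)$, since a finite cover by intervals has a subcover of
multiplicity at most two. It also satisfies $\nu(3I)\le3Q^k|I|$, since
$3I\not\subset\Omega_k$. So $A=I\cap\Omega_{k+1}$ has
$|A|\le2Q^{-k-1}\nu(I)\le6|I|/Q$, and (\ref{E:Ainf}) gives
\[
\nu(A)\le6\,\omega(C/Q)\nu(I)\le\nu(I)/2.
\]
Thus $\nu\{f_u>Q^k\}\le\nu(\Omega_k)\le2^{1-k}$. Part (1) follows, for any $q>1$
with $Q^{q-1}<2$.

\emph{Slices.} Here we follow \cite{R2}. Assume the SSC, let $K$ be the
attractor, and let $T:K\to K$ be the $\mu$-preserving map equal to
$\varphi_i^{-1}$ on $\varphi_i(K)$. For $w\in\mathcal A^n$, the conditional
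measure of $\varphi_w(K)$ is the derivative of $p_wP_u\varphi_w\mu$ with respect
to $P_u\mu$. Hence by (\ref{E:rot}), for $\mu$-a.e.\ $x\in\varphi_w(K)$,
\[
\mu_{u,x}(\varphi_w(K))=p_wr^{-n}\,\frac{f_{u_n}(P_{u_n}T^nx)}{f_u(P_ux)}.
\]
Given $\epsilon>0$, the $\mu$-measure of the set where the numerator lies
outside $[e^{-\epsilon n},e^{\epsilon n}]$ is at most
$Ce^{-\epsilon n}+Ce^{-(q-1)\epsilon n}$. By the Borel--Cantelli lemma and the
law of large numbers, for $\mu$-a.e.\ $x$ the level $n$ cylinder containing $x$
has $\mu_{u,x}$-measure $r^{n(\dim\mu-1)+o(n)}$. In view of the SSC this proves
part (2).
\end{proof}

\subsection*{Proofs of Corollaries \ref{C:iff} and \ref{C:sets}}

Here and in Section \ref{S4} we write
\[
\phi(z)=\sum_{k\in\mathcal A}p_k\exp(2\pi i\,\re(za_k)).
\]

\begin{proof}[Proof of Corollary \ref{C:iff}]
If (2) fails then (H) holds, so (1) fails by Theorem \ref{T:main}. The converse
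is the argument of \cite[Section 3]{R1}. Assuming (2), conjugate $\Phi$ by a
similarity so that all $a_k\in2\Z[\theta]$. The distance from
$\re(a_k\theta^n)$ to $\Z$ then decays exponentially as $|n|\to\infty$. Hence
$\phi(\theta^n)\to1$ exponentially, uniformly in the weights. By avoiding
finitely many hyperplanes, choose nearly equal weights with $\dim\mu>1$ and
$\phi(\theta^n)\ne0$ for all $n\in\Z$. There is then $\delta>0$ with
$|\widehat\mu(\overline\theta{}^N)|=\prod_{n\le N}|\phi(\theta^n)|>\delta$ for
all $N$. So each of the open sets
$\{u\in S:\sup_{\xi\ge n}|\widehat\mu(\xi u)|>\delta\}$ is dense. For $u$ in
their intersection $P_u\mu$ is not absolutely continuous, and hence is singular
by the law of pure types.
\end{proof}

\begin{proof}[Proof of Corollary \ref{C:sets}]
Let $1<s<s'<\dim_HK$. For small $\rho$ there are $\rho^{-s'}$ or more points of
$K$ which are $3\rho$-separated. Each lies in a cylinder $\varphi_w(K)$ with
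diameter in $[\rho/C,\rho]$, and these cylinders are disjoint. The linear parts
of the maps $\varphi_w$ take at most $(\log\frac1\rho)^C$ values, and we keep
the words with the most common value.

In case (b) append a letter to these words, if necessary, to make the common
rotation irrational. In case (a) replace each $w$ by the words $wiw_0$,
$i\in\mathcal A$. Here $w_0$ is a fixed word of length $o(\log\frac1\rho)$,
chosen so that the sets $\varphi_{iw_0}(K)$ are disjoint and the total length
is prime. As in the proof above, (H) is preserved. In both cases, for small
$\rho$, we get a homogeneous subsystem with the SSC, irrational rotation,
property (H) and dimension greater than $s$.

Apply Theorem \ref{T:main} to its measure with equal weights. By H\"older's
inequality there is $\delta>0$ such that, for each $u$, the set
\[
Y_u=\{y\::\:\dim_H(K\cap P_u^{-1}\{y\})\ge s-1\}
\]
contains a Borel set of length at least $\delta$. By self-similarity, $Y_u$ then
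contains a Borel set with positive lower density at every point of $P_uK$. So it
contains almost all of $P_uK$, by Lebesgue's density theorem (compare
\cite{R2,JS1}). Let $s\to\dim_HK$. The matching upper bound holds for almost
every $y$ by \cite[Theorem 7.7]{M}.
\end{proof}

\section{Proof of Proposition \ref{P:entropy}}\label{S3}

We average $L^1$ norms at single scales over the rotation. A similar use of
$L^1$ norms is made in \cite{JS1}. Let
$h_\rho=\rho^{-1}(1_{[0,\rho)}-1_{[\rho,2\rho)})$, and for $L\ge1$ and $v\in S$
set
\[
\Delta_L(v)=\sup\{\|P_v\mu*h_\rho\|_1\::\:2^{-L}\le\rho\le2^{-L}/r\}.
\]
Since $\|h_\rho(\cdot-y)-h_\rho\|_1\le4|y|/\rho$, the function $\Delta_L$ is
$C2^L$-Lipschitz.

\begin{lem}\label{L:average}
There exists $\delta>0$ with $\int_S\Delta_L(v)\,dv\le C2^{-\delta L}$ for all
$L\ge1$.
\end{lem}

\begin{proof}
The $L^q$ dimension of a self-similar measure tends to its Hausdorff dimension
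as $q\downarrow1$ \cite[Theorem 5.1 and Remark 5.2]{SS}. By Markov's inequality,
there are therefore $s>1$ and $\delta>0$ such that the dyadic squares of side
$2^{-L}$ and mass greater than $2^{-sL}$ have total mass at most
$C2^{-\delta L}$. These squares contribute at most $C2^{-\delta L}$ to
$\Delta_L$. Let $\mu'$ be the restriction of $\mu$ to the other squares. Then
\[
\int_{|z|\le2^{L+i}}|\widehat{\mu'}(z)|^2\,dz\le C4^{L+i}2^{-sL}
\quad\text{for }i\ge0.
\]
We have $|\widehat{h_\rho}(\xi)|\le C\min\{\rho|\xi|,(\rho|\xi|)^{-1}\}$. So, by
Plancherel's theorem and polar coordinates,
\[
\int_S\sup_\rho\|P_v\mu'*h_\rho\|_2^2\,dv\le
C\int_\C|\widehat{\mu'}(z)|^2\min\Big\{\frac{|z|}{2^L},\frac{2^L}{|z|}\Big\}^2
\frac{dz}{|z|}\le C2^{(1-s)L}.
\]
The functions $P_v\mu'*h_\rho$ are supported in a fixed interval, so the
Cauchy--Schwarz inequality completes the proof.
\end{proof}

\begin{proof}[Proof of Proposition \ref{P:entropy}]
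The number $\lambda/r$ is algebraic and is not a root of unity. By Baker's
theorem \cite[Theorem 3.1]{B}, $|(\lambda/r)^n-1|\ge(2n)^{-C}$ for $n\ge1$. The
Erd\H os--Tur\'an inequality then shows that $u_0,\dots,u_{n-1}$ have
discrepancy at most $Cn^{-\delta'}$, for some $\delta'>0$ and all $u$. By
Koksma's inequality (see \cite[Chapter 2]{KN} for both) and Lemma
\ref{L:average},
\[
\sum_{m<n}\Delta_L(u_m)\le Cn2^{-\delta L}+C2^Ln^{1-\delta'}.
\]
For $l\ge L$ choose $m=m(l)\ge0$ with $2^{-l}r^{-m}\in[2^{-L},2^{-L}/r]$. By
(\ref{E:rot}) and the triangle inequality,
$\|P_u\mu*h_{2^{-l}}\|_1\le\Delta_L(u_m)$. We have $m(l)\le Cl$, and each value
of $m$ occurs for boundedly many $l$. For $l<L$ the norm is at most $2$. Taking
$2^L$ comparable to $j^{\delta'/2}$ we get, for some $c\in(0,1/2)$,
\begin{equation}\label{E:sum}
\sum_{l=1}^j\|P_u\mu*h_{2^{-l}}\|_1\le Cj^{1-2c}.
\end{equation}

Let $\mathcal D_l^y$ be the partition of $\R$ into dyadic intervals of length
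$2^{-l}$, translated by $y$. The entropy of the vector $(p,1-p)$ is at least
$\log2-|2p-1|$. Therefore,
\[
\int_0^1H(P_u\mu,\mathcal D_l^y\mid\mathcal D_{l-1}^y)\,dy\ge
\log2-\tfrac12\|P_u\mu*h_{2^{-l}}\|_1.
\]
Summing over $l$ and using (\ref{E:sum}), we find $y$ with
\[
\sum_{I\in\mathcal D_j^y}P_u\mu(I)\log\left(2^jP_u\mu(I)\right)\le Cj^{1-2c}.
\]
There are $O(2^j)$ nonzero terms, and each is at least $-2^{-j}$. So the
intervals with $\log(2^jP_u\mu(I))>j^{1-c}$ have total mass at most $Cj^{-c}$.
Let $\sigma''$ be the restriction of $P_u\mu$ to their union, and let
$\sigma'=P_u\mu-\sigma''$.
\end{proof}

\section{Proof of Proposition \ref{P:fourier}}\label{S4}

Let $\F=\R$ if $\lambda$ is real, and $\F=\C$ otherwise. If (H1) holds, put
$\tau=0$ and let $a$ be any nonzero difference $a_j-a_i$. Otherwise take $\tau$
from (H2) and let $a$ be its denominator $a_j-a_i$. In both cases $\tau\in\F$.
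Let $f(X)=\sum_{i=0}^df_iX^i$ be the minimal polynomial of $\theta$ over $\Z$,
and set $B=\sum_i|f_i|$. We equip $\R^2$ with the maximum norm.

For $\zeta\in\F$ and $t\in\Z$ let
\[
x_t(\zeta)=\left(\re(\zeta\theta^t),\,\re(\tau\zeta\theta^t)\right)\in\R^2,
\]
and let $y_t(\zeta)\in\Z^2$ be obtained by applying $\lfloor\cdot+\frac12\rfloor$
to both coordinates. For a sequence $y=(y_t)$ write
$(\partial y)_t=\sum_if_iy_{t+i}$. The \emph{digits} of $\zeta$ are the vectors
$(\partial y(\zeta))_t$. Put
\[
D(\zeta)=\{t\in\Z\::\:(\partial y(\zeta))_t\ne0\}
\quad\text{and}\quad k_N(\zeta)=|D(\zeta)\cap[0,N)|.
\]
Since $\partial x(\zeta)=0$, the digits have norm at most $B/2$, and
\begin{equation}\label{E:digit}
t\in D(\zeta)\ \Longrightarrow\
\max_{0\le i\le d}\mathrm{dist}(x_{t+i}(\zeta),\Z^2)\ge1/B.
\end{equation}
Multiplying $\zeta$ by $\lambda$ shifts its digits one place to the right. If
$|\zeta|\le\rho_0:=r^d/(4+4|\tau|)$ then $D(\zeta)\subset[0,\infty)$.

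The following proposition is proven in Section \ref{S5}.

\begin{prop}\label{P:count}
Assume \textup{(H)}.
\begin{enumerate}
\item As $N\to\infty$ we have $k_N(\zeta)/\log N\to\infty$, uniformly over
$\zeta\in\F$ with $r\rho_0/4\le|\zeta|\le\rho_0$.
\item Let $c,\epsilon\in(0,1)$, let $N$ be a power of $2$ which is large in
terms of $c$ and $\epsilon$, and let $1\le k\le N^{1-c}$. Suppose that
$\Lambda\subset\{\zeta\in\F:|\zeta|\le\rho_0,\ k_{2N}(\zeta)\le k\}$, and that
distinct points of $\Lambda$ are more than $r^N$ apart. Then
$|\Lambda|\le e^{\epsilon k}$.
\end{enumerate}
\end{prop}

\begin{proof}[Proof of Proposition \ref{P:fourier}]
We have $\widehat\nu(\xi)=\prod_{n\ge0}\phi(\xi\overline u\lambda^n)$. Since $a$
and $\tau a$ are differences of translations, there is $b_0>0$ with
\[
|\phi(z)|\le\exp\left(-b_0\,\mathrm{dist}(x_0(za),\Z^2)^2\right).
\]
Let $j$ be large, let $T$ be the least integer with $2^{j+1}|a|r^T\le\rho_0$,
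and set $\zeta(\xi)=\xi\overline ua\lambda^T$. On the support of $\psi_j$ we
have $r\rho_0/4\le|\zeta(\xi)|\le\rho_0$. The $n$th factor of
$\widehat\nu(\xi)$ is controlled by $x_{T-n}(\zeta(\xi))$.

For $N\le T-d$ let $\nu_N$ be the law of $\sum_{n\ge T-N-d}P_u(\lambda^nX_n)$,
and put $R_N=r^{N-T}/|a|$. The measure $\nu_N$ is a convolution factor of $\nu$,
and it is supported in $[-C/R_N,C/R_N]$. If $|\xi'-\xi|\le2R_N$ then
$|\zeta(\xi')-\zeta(\xi)|\le2r^N$, so $x_t(\zeta(\xi'))$ is within $1/(2B)$ of
$x_t(\zeta(\xi))$ for $t\le N-C$. Hence by (\ref{E:digit}) there is
$b\in(0,1)$ with
\begin{equation}\label{E:decay}
|\widehat{\nu_N}(\xi')|\le Ce^{-bk_N(\zeta(\xi))}
\quad\text{whenever }|\xi'-\xi|\le2R_N.
\end{equation}

Let $N_0$ be the largest power of $2$ not exceeding $T-d$; it is comparable to
$j$. Call $\xi\in\mathrm{supp}\,\psi_j$ \emph{exceptional} if
$k_{N_0}(\zeta(\xi))\le\frac14N_0^{1-c/2}$. At the other points of
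$\mathrm{supp}\,\psi_j$, (\ref{E:decay}) gives
$|\widehat\nu(\xi)|\le\exp(-j^{1-c})$.

Let $\xi$ be exceptional, and abbreviate $k_n=k_n(\zeta(\xi))$. Start with
$N=N_0/2$, and halve $N$ as long as $k_{2N}>4k_N$. At every stage,
\[
k_{2N}\le(2N/N_0)^2k_{N_0}\le N^2N_0^{-1-c/2}.
\]
By Proposition \ref{P:count}(1), $k_n\ge1$ for all large $n$. So the process
stops at some $N\ge\sqrt{N_0}$. With $k=k_{2N}$ we then have
\[
k\le4k_N,\qquad k\le N^{1-c/2},\qquad k\ge100\,b^{-1}\log j,
\]
where the last inequality again comes from Proposition \ref{P:count}(1). Call
$(N,k)$ the type of $\xi$. There are at most $Cj^2$ types.

From each type choose a maximal set of points which are more than $R_N$ apart.
By Proposition \ref{P:count}(2) it has at most $e^{bk/16}$ elements. List all
the chosen points as $\xi_1,\xi_2,\dots$, in order of non-increasing $R_N$. If
$\xi_l$ has type $(N,k)$, put
\[
\chi_l(\xi)=\widehat W\Big(\frac{\xi-\xi_l}{R_N}\Big)\quad\text{and}\quad
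\widetilde\chi_l=\chi_l\prod_{i<l}(1-\chi_i).
\]
The function $\chi=\sum_l\widetilde\chi_l=1-\prod_l(1-\chi_l)$ takes values in
$[0,1]$ and equals $1$ at every exceptional point. Define $g_j$ by
$\widehat{g_j}=\psi_j\chi\widehat\nu$. The second inequality in the proposition
holds, and it remains to bound $\|g_j\|_1$.

Each point lies in the supports of boundedly many $\chi_i$ of any one type.
Because of the ordering, this gives $|\widetilde\chi_l'|\le Cj^2/R_N$. The
function $G=\widetilde\chi_l\widehat{\nu_N}$ is supported in an interval of
length $4R_N$, and satisfies $|G|\le Ce^{-bk/4}$ and $|G'|\le Cj^2/R_N$. So its
inverse Fourier transform has $L^1$ norm at most
\[
C\|G\|_2^{1/2}\|G'\|_2^{1/2}\le Cje^{-bk/8}.
\]
Passing from $G$ to $\psi_j\widetilde\chi_l\widehat\nu$ amounts to convolving
with a measure of bounded total variation. Summing over $l$,
\[
\|g_j\|_1\le\sum_{(N,k)}Cje^{-bk/16}\le Cj^{3-100/16}\le j^{-2}.\qedhere
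\]
\end{proof}

\section{Proof of Proposition \ref{P:count}}\label{S5}

In this section intervals are intervals of integers, and the constants $C$
depend only on $\theta$ and $\tau$.

\subsection*{Digits confined to a few intervals}

We use the following consequence of the $p$-adic Subspace Theorem, due to
Evertse \cite[Theorem 2]{E}. The absolute values $\|\cdot\|_w$ of a number field
are normalized so that the product formula holds.

\begin{thm}\label{T:evertse}
Let $\Sigma$ be a finite set of places of a number field which contains the
infinite ones, and let $v\in\Sigma$, $p\ge1$ and $\epsilon>0$. There is
$\delta>0$ with the following property. If $z_1,\dots,z_p$ are algebraic
integers of the field and no nonempty subsum of them vanishes, then
\[
\|z_1+\dots+z_p\|_v\prod_{i=1}^p\prod_{w\in\Sigma}\|z_i\|_w\ge
\delta Z^{-\epsilon}\max_i\|z_i\|_v,
\]
where $Z$ is the largest modulus of a conjugate of one of the $z_i$.
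\end{thm}

\begin{lem}\label{L:subspace}
There exists $c_0\in(0,1)$ such that the following holds for $\beta\in(0,1)$,
$M\ge1$ and all $n$ which are large in terms of $\beta$ and $M$. Let
$\zeta\in\F$ and $y_0,y_1,\ldots\in\Z^2$ satisfy $|\zeta|\le n^2$ and
$|y_t-x_t(\zeta)|\le n$ for $t\ge0$. Suppose that
\[
\{0\}\cup\{0\le t<n\::\:(\partial y)_t\ne0\}
\]
is covered by at most $c_0\beta M$ intervals of length $n/M$. Then
$|\zeta|\le r^{(1-\beta)n}$.
\end{lem}

\begin{proof}
Put $y_t=0$ for $t<0$ and write $(\partial y)_t=(e_t,e_t')$. These vectors are
$O(n^2)$ and vanish for $t<-d$. Let
$\sum_{j<d}\gamma_jX^j=\theta f(X)/(X-\theta)$. Since $f(\theta)=0$,
rearranging the sum gives
\begin{equation}\label{E:telescope}
\sum_{t<n}(\partial y)_t\lambda^t=\lambda^n\sum_{j<d}\gamma_jy_{n+j}.
\end{equation}
The polynomial $\sum\gamma_jX^j$ vanishes at all roots of $f$ except $\theta$.
Replacing $y_{n+j}$ by $x_{n+j}(\zeta)$, we obtain
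\begin{equation}\label{E:value}
\sum_{t<n}e_t\lambda^t=\kappa\zeta+O(nr^n),\qquad
\sum_{t<n}e_t'\lambda^t=\kappa\tau\zeta+O(nr^n),
\end{equation}
where $\kappa=\theta f'(\theta)$ if $\F=\R$, and $\kappa=\theta f'(\theta)/2$
otherwise.

If (H1) holds put $b_t=e_t$, and otherwise put $b_t=\tau e_t-e_t'$. We claim
that there is a place $v$ of $\Q(\theta,\tau)$, depending only on $\theta$ and
$\tau$, with
\begin{equation}\label{E:small}
\|\lambda\|_v<1\quad\text{and}\quad
\Big\|\sum_{t<n}b_t\lambda^t\Big\|_v\le n^C\|\lambda\|_v^n.
\end{equation}
If $\theta$ is not an algebraic integer, take a finite place with
$\|\theta\|_v>1$ and use (\ref{E:telescope}). If $\theta$ has a conjugate
$\theta'\notin\{\theta,\overline\theta\}$ with $|\theta'|>1$, take the place of
the embedding $\theta\mapsto\theta'$. It sends $\sum\gamma_jX^j$ to a polynomial
vanishing at $\theta$ and $\overline\theta$, and so it sends the last sum in
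(\ref{E:telescope}) to a vector of size $O(n)$. If (H1) fails, take the place of
the given embedding in $\C$ and use (\ref{E:value}). This proves the claim.

Set $\epsilon=c_0\beta$; the covering assumption forces $1/M\le\epsilon$. The
support of $\partial y$ in $[-d,n)$ splits into $p\le2\epsilon M$ disjoint blocks
$J_i$ of diameter at most $n/M$. Put $t_i=\min J_i$ and
$z_i=\sum_{t\in J_i}b_t\lambda^t$. Discard a maximal collection of blocks whose
$z_i$ add up to zero. The sum of $e_t\lambda^t$ over the discarded blocks is
then also zero; when (H1) fails this is because $\tau\notin\Q(\theta)$. No
nonempty subsum of the remaining $z_i$ vanishes.

Let $Q$ be a positive integer for which $Q\lambda$, $Q\theta$ and $Q\tau$ are
algebraic integers. Let $\Sigma$ consist of the infinite places and those
dividing $Q$. Then $v\in\Sigma$, and $\lambda$ and $Q$ are $\Sigma$-units. For
large $n$, the absolute value of $\lambda^{-t_i}z_i$ is at most $e^{Cn/M}$ at
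the places in $\Sigma$, and at most $1$ at the others. By the product formula,
the remaining blocks satisfy
\[
\prod_{w\in\Sigma}\|z_i\|_w\le e^{Cn/M}\quad\text{and}\quad
\|z_i\|_v\ge e^{-Cn/M}\|\lambda\|_v^{t_i}.
\]
If any blocks remain, apply Theorem \ref{T:evertse} to the algebraic integers
$Q^nz_i$, for which $Z\le e^{Cn}$. Together with (\ref{E:small}) it gives, for
large $n$,
\[
\|\lambda\|_v^{t_i}\le e^{C\epsilon n}\|\lambda\|_v^n
\quad\text{for each remaining block.}
\]
So $t_i\ge(1-C\epsilon)n\ge(1-\beta/2)n$, provided that $c_0$ is small. Whether
or not any blocks remain, (\ref{E:value}) now yields
$|\zeta|\le Cn^2r^{(1-\beta/2)n}$, which proves the lemma.
\end{proof}

\subsection*{Trees of frequencies}

Set $c_1=c_0/16$. When $\beta$ is fixed, the \emph{core} of an interval
$I=[t_0,t_0+n)$ is $I^\circ=[t_0,t_0+(1-\beta)n)$.

\begin{defn}
A \emph{tree of height} $s\ge0$ consists of \emph{leaves} $\zeta_\omega\in\F$,
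for $\omega\in\{0,1\}^s$, and \emph{times} $t(w)\in\Z$, for the binary words $w$
of length less than $s$, which we call nodes. The times must increase strictly
along each branch, and
\[
r^{t(w)+2}\le|\zeta_\omega-\zeta_{\omega'}|\le r^{t(w)-1}
\]
whenever $w$ is the longest common prefix of $\omega\ne\omega'$.
\end{defn}

The next lemma is a robust version of Lemma \ref{L:subspace}, in which nonzero
digits are allowed outside the few intervals. It is essential that each of them
costs $\log M$ rather than $\log n$.

\begin{lem}\label{L:local}
There exists $C_1=C_1(\theta,\tau)$ such that the following holds. Let
$\beta\in(0,1)$, and let $M$ and $n$ be powers of $2$, with $c_1\beta M\ge1$ and
$n$ large in terms of $\beta$ and $M$. Let $I$ be an interval of length $n$, and
let $G$ be a union of at most $c_1\beta M$ of its $M$ equal subintervals.
Consider a tree of height $s$, with all times in $I^\circ$, whose leaves satisfy
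$|D(\zeta_\omega)\cap I\setminus G|\le k$ for an integer $k\ge0$. Then
$s\le C_1k\log M$.
\end{lem}

\begin{proof}
After multiplying the leaves by a power of $\theta$ we may assume that
$I=[0,n)$. Suppose that $s\ge1$, and put $\ell=n/M$ and $m=\lceil\ell/s\rceil$.
Choose independently and uniformly $\omega_1,\dots,\omega_m\in\{0,1\}^s$ and
shifts $\sigma_1,\dots,\sigma_m\in[0,\ell)$, and set
\[
\Xi=\sum_{i=1}^m\lambda^{\sigma_i}\zeta_{\omega_i}.
\]
We estimate the entropy of $\Xi$ in two ways.

Let $\mathcal D_l$ be the partition of $\C$ into dyadic squares of side
$2^{-l}$. For $t\ge0$ let $l_-(t)$ be the largest integer $l$ with
$2^{-l}\ge4r^{t-1}$, and let $l_+(t)$ be the least with $2^{1-l}\le r^{t+2}$.
Let $Z$ be an independent uniform point of a square in $\mathcal D_{l_-(0)}$,
and put
\[
h(l)=H(\mathcal D_l(\Xi+Z)\mid Z,\sigma_1,\dots,\sigma_m).
\]
This is a non-decreasing function of $l$. Write
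$t^*=\lfloor(1-\beta/2)n\rfloor$ and $l^*=l_+(t^*)$.

Say that the $i$th summand splits at $t$ if the branch $\omega_i$ contains a
node $w$ with $t(w)+\sigma_i=t$, and let $\pi_t$ be the probability of this
event. Then $\sum_t\pi_t=s$ and $\pi_t\le\min\{1,s/\ell\}$. Since
$\ell\le\beta n/2$, we have $\pi_t=0$ unless $0\le t\le t^*$. From the choice of
$m$ we get $m\pi_t\le2$. So the probability that some summand splits at $t$ is
$1-(1-\pi_t)^m\ge m\pi_t/3$.

On this event, condition on $Z$, the shifts, the least $i$ which splits at $t$,
the corresponding node $w$, and all $\omega_{i'}$ with $i'\ne i$. Then
$\omega_i$ is uniform among the extensions of $w$. The possible values of $\Xi$
form a set of diameter at most $r^{t-1}$, made up of two equally likely parts at
distance at least $r^{t+2}$. With probability at least $1/2$ over $Z$, the
translate of this set by $Z$ lies in one square of $\mathcal D_{l_-(t)}$. No
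square of $\mathcal D_{l_+(t)}$ meets both translated parts. Since conditioning
does not increase entropy,
\[
h(l_+(t))-h(l_-(t))\ge\tfrac16m\pi_t\log2.
\]
The intervals $[l_-(t),l_+(t)]$ have bounded overlap, so summing over $t$ gives
\begin{equation}\label{E:lower}
ms\le Ch(l^*).
\end{equation}

For the upper bound, put $y_t=\sum_iy_t(\lambda^{\sigma_i}\zeta_{\omega_i})$,
which is within $m/2$ of $x_t(\Xi)$. The set
$G'=[0,\ell)\cup(G+[0,\ell))$ is covered by at most
$2c_1\beta M+1\le c_0(\beta/4)M$ intervals of length $\ell$. Let $Y$ be the
restriction of $\partial y$ to $I\setminus G'$. If $t\in I\setminus G'$ then
$t-\sigma_i\in I\setminus G$ for all $i$. Hence $Y$ is an integer vector with at
most $2n$ coordinates, whose absolute values add up to at most $b:=Bmk$.

Consider two outcomes with the same shifts and the same $Y$, and denote by
$\Xi,\Xi'$ and $y,y'$ the corresponding values. Then $|\Xi-\Xi'|\le m/r\le n^2$,
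and $\partial(y-y')$ vanishes on $I\setminus G'$. Lemma \ref{L:subspace}, with
$\beta/4$ in place of $\beta$, gives
\[
|\Xi-\Xi'|\le r^{(1-\beta/4)n}<2^{-l^*}.
\]
Therefore $h(l^*)\le H(Y)+\log4$. As $ms\ge\ell$ is large, (\ref{E:lower})
yields $ms\le CH(Y)$. This is impossible if $k=0$. If $k\ge1$ then $Y$ takes at
most $2^b\binom{2n+b}b\le(2e(1+2n/b))^b$ values. Writing $x=s/(Bk)$ and using
$n\le Mms$, we get
\[
x\le C\log\left(2e(1+2Mx)\right).
\]
It follows that $x\le C\log M$.
\end{proof}

Taking $\beta=1/2$, $k=0$ and a tree of height $1$ gives the following.

\begin{cor}\label{C:unique}
For each power of two $M\ge2/c_1$ there is a power of two $n_1=n_1(M)\ge M$ with
the following property. Let $I$ be an interval whose length is a power of $2$
and at least $n_1$, let $t$ lie in its left half, and let $\zeta,\zeta'\in\F$
satisfy $r^{t+2}\le|\zeta-\zeta'|\le r^{t-1}$. Then $D(\zeta)\cup D(\zeta')$
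meets more than $c_1M/2$ of the $M$ equal subintervals of $I$.
\end{cor}

\begin{proof}[Proof of Proposition \ref{P:count}(1)]
Let $r^{t+1}<|\zeta|\le r^t$, so that $0\le t\le C$. Apply Corollary
\ref{C:unique} with $\zeta'=0$ and $I=[t,t+n_1M^i)$. For each $i\ge1$, the set
$D(\zeta)$ has at least $c_1M/2-1$ points in $[t+n_1M^{i-1},t+n_1M^i)$. Thus
$k_N(\zeta)\ge(c_1M/2-1)\log N/\log M-O_M(1)$, and $M$ can be arbitrarily large.
\end{proof}

\subsection*{Concentration of sparse sets}

To apply Lemma \ref{L:local} we need intervals in which nearly all nonzero
digits lie in a small proportion of the subintervals. We find them by a
Calder\'on--Zygmund stopping time argument.

\begin{lem}\label{L:corona}
Given $c,\gamma\in(0,1)$ there exist $\beta\in(0,1/2]$ and $J\ge1$ such that the
following holds. Let $N$ be a large power of $2$, and let $D\subset[0,2N)$
satisfy $|D|\le N^{1-c}$. Then there is a family of triples $(I,j,G)$ with these
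properties.
\begin{enumerate}
\item $I$ is an interval meeting $D$, whose length is a power of $2$ in
$[N^{c/2},N]$. The integer $j$ satisfies $(c_1\beta)^{-1}\le2^j\le2^J$, and $G$
is a union of at most $c_1\beta2^j$ of the $2^j$ equal subintervals of $I$.
\item No integer lies in more than two of the cores $I^\circ$, and at most
$\gamma|D|$ points of $D$ lie in none of them.
\item $\sum j\cdot|D\cap I\setminus G|\le2\gamma|D|$, where the sum is over the
family.
\end{enumerate}
\end{lem}

\begin{proof}
Let $\beta$ be a small negative power of $2$, and put $Q=(c_1\beta)^{-1}$. By
averaging over translations, we may translate the dyadic grid so that
\begin{equation}\label{E:tails}
\sum_I|D\cap I\setminus I^\circ|\le\beta|D|\log_2N,
\end{equation}
where $I$ runs over the dyadic intervals with length in $[N^{c/2},N]$.

The density of an interval $I$ is $|D\cap I|/|I|$. The dyadic intervals of
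length $N$ which meet $D$ are declared to be stopping intervals. The successors
of a stopping interval $I$ are its maximal dyadic subintervals whose density is
at least $Q$ times that of $I$, and they are again stopping intervals. They have
total length at most $|I|/Q$, and density at most $2Q$ times that of $I$. Let
$G_j(I)$ be the union of the successors of length at least $2^{-j}|I|$, and let
$\mathcal S$ be the family of stopping intervals of length at least $N^{c/2}$.

Let $x\in D$ belong to exactly $g$ members of $\mathcal S$. The shortest dyadic
interval around $x$ with length at least $N^{c/2}$ has density at least
$N^{-c/2}/2$, and at most $Q(2Q)^{g-1}N^{-c}$. Hence
\begin{equation}\label{E:many}
g\ge\frac{c\log_2N}{2\log_2(2Q)}.
\end{equation}
Suppose that $x\in I\setminus G_j(I)$, with $I\in\mathcal S$ and $1\le j\le J$.
Then $I$ is the smallest stopping interval containing the dyadic interval of
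length $2^{-j}|I|$ around $x$. So this length determines the pair $(I,j)$, and
\begin{equation}\label{E:pairs}
\sum_{I\in\mathcal S}\sum_{j=1}^J|D\cap I\setminus G_j(I)|\le|D|\log_2N.
\end{equation}

Call $I\in\mathcal S$ good if
$j|D\cap I\setminus G_j(I)|\le\gamma|D\cap I^\circ|$ for some integer
$j\in[\log_2Q,J]$. Let $A$ be the sum of $1/j$ over this range. By
(\ref{E:pairs}), the sum of $|D\cap I^\circ|$ over the members of $\mathcal S$
which are not good is at most $|D|\log_2N/(\gamma A)$. Combining this with
(\ref{E:tails}) and (\ref{E:many}), the number of points of $D$ which lie in no
core of a good interval is at most
\[
\frac{2\log_2(2Q)}c\Big(\beta+\frac1{\gamma A}\Big)|D|.
\]
This is at most $\gamma|D|$ if we first take $\beta$ small and then $J$ large.
Finally, choose a minimal family of good intervals whose cores have the same
union as all the good cores. These cores overlap at most twice. Attach to each
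chosen $I$ an integer $j$ for which it is good, and the set $G=G_j(I)$. Then
(1)--(3) hold.
\end{proof}

\subsection*{Completion of the proof}

\begin{proof}[Proof of Proposition \ref{P:count}(2)]
We attach three labels to each $\zeta\in\Lambda$, show that together they
determine $\zeta$, and count them. The parameters are chosen in the order
$\eta$, $M$, $\gamma$, $N$. Fix $\eta\in(0,1)$ with
$4^\eta2^{48\eta/c}\le e^{\epsilon/2}$, and write
$D_\zeta=D(\zeta)\cap[0,2N)$.

\emph{The first label.} Let $M=2^b$ be so large that $0<2b/(c_1M/8-1)\le\eta$,
and let $n_1=n_1(M)$ be as in Corollary \ref{C:unique}. For a dyadic interval
$I\subset[0,N)$ with $|I|\ge n_1$, let $I^*$ be the interval with the same left
endpoint and twice the length. Call $I$ \emph{busy} if $D_\zeta$ meets more than
$c_1M/4$ of the $M$ equal subintervals of $I^*$.

Let $m_i$ be the number of dyadic intervals of length $2^i$ meeting $D_\zeta$,
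and let $m_i'$ be the number of busy intervals of length $2^i$. If $I$ is busy,
one half of $I^*$ contains more than $c_1M/8$ of these occupied subintervals.
Each dyadic interval is a half of at most two intervals $I^*$. Thus
\[
m_{i+1-b}-m_i\ge(c_1M/8-1)\,m_i'/2.
\]
The left sides add up to at most $bk$, so there are at most $\eta k$ busy
intervals. The first label is the family $\mathcal T$ of busy intervals all of
whose dyadic ancestors in $[0,N)$ are busy. It is a rooted subtree of the binary
tree, possibly empty, and so it takes at most $4^{\eta k}$ values. Let $U$ be
the union of the members of $\mathcal T$ of length $n_1$. Note that
$|U|\le n_1k$.

We claim that if $\zeta,\zeta'\in\Lambda$ have the same first label, then
\begin{equation}\label{E:inU}
r^{t+1}<|\zeta-\zeta'|\le r^t\ \Longrightarrow\ t\in U.
\end{equation}
Indeed $0\le t<N$. If $t\notin U$, the largest dyadic interval $I\subset[0,N)$
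which contains $t$ and is not in $\mathcal T$ has length at least $n_1$, and is
busy for neither point. This contradicts Corollary \ref{C:unique} for $I^*$.

\emph{The second label.} Let $\gamma>0$ be small, and apply Lemma
\ref{L:corona} to each $D_\zeta$. The second label records those triples
$(I,j,G)$ whose core meets $U^+=U+[0,n_1)$, together with the numbers
$k_I=|D_\zeta\cap I\setminus G|$.

All dyadic intervals which meet $U$ and have length in $[n_1,N]$ belong to
$\mathcal T$. The number of them with a given length is a non-increasing
function of that length. So for large $N$ the set $U$ is covered by at most
$4\eta k/(c\log_2N)$ intervals of length at most $N^{c/2}/4$, and $U^+$ by the
same number of intervals of length at most $N^{c/2}/2$. A core which meets one
of the latter contains one of its endpoints. Hence at most
\[
R:=\frac{16\eta k}{c\log_2N}
\]
triples are recorded. For large $N$ there are fewer than $N^3$ possibilities for
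$(I,j,G,k_I)$. So the second label takes at most $N^{3R}=2^{48\eta k/c}$ values.

The first two labels divide $\Lambda$ into at most $e^{\epsilon k/2}$ classes.
Fix a class $\Lambda'$. It remains to show that $|\Lambda'|\le e^{\epsilon k/2}$.

\emph{Trees in a class are short.} Consider a tree of height $s$ with leaves in
$\Lambda'$ and times in $U$. We show that
\begin{equation}\label{E:height}
s\le\gamma'k,\quad\text{where }\gamma'=2(C_1+n_1)\gamma.
\end{equation}
Partition the union of the recorded cores into disjoint, possibly empty,
intervals $I'\subset I^\circ$, one for each recorded triple. We build a branch,
starting from the root, by the following two rules.

Suppose that we first enter one of the intervals $I'$ at a node $w$. Since $I$
meets $U$, it lies to the left of $2N$. Since also $D(\zeta)\subset[0,\infty)$,
we have $|D(\zeta)\cap I\setminus G|=k_I$ for all $\zeta\in\Lambda'$. Suppose
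that every branch from $w$ has at least $s'$ nodes with times in $I'$. Choosing
one leaf below each descendant of $w$ at depth $s'$ gives a tree of height $s'$
with times in $I^\circ$. Lemma \ref{L:local}, with $2^j$ in place of $M$, then
gives $s'\le C_1jk_I$. So we can continue along a branch with at most $C_1jk_I$
times in $I'$, and we follow it until it leaves $I'$ or ends.

Suppose instead that we are at a node whose time $t$ lies in no recorded core.
By Corollary \ref{C:unique}, if $\zeta$ and $\zeta'$ are leaves below different
children of this node, then $D(\zeta)\cup D(\zeta')$ meets $[t,t+n_1)$. So one
of the two children has the property that $D(\zeta)$ meets $[t,t+n_1)$ for every
leaf $\zeta$ below it. We move to that child.

Let $\zeta$ be the leaf which is reached. By Lemma \ref{L:corona}(3), at most
$2C_1\gamma k$ nodes of the branch have times in recorded cores. Let $t$ be the
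time of any other node of the branch, and take
$x\in D_\zeta\cap[t,t+n_1)\subset U^+$. There are two possibilities. Either $x$
is one of the at most $\gamma k$ points of $D_\zeta$ which lie in no core of its
family. Or $x$ lies in a core, which is then recorded and has its left endpoint
in $(t,t+n_1)$. Consequently,
\[
s\le2C_1\gamma k+n_1(\gamma k+R).
\]
Since $R\le\gamma k$ for large $N$, this proves (\ref{E:height}).

\emph{The third label.} The following is a metric version of Littlestone's
mistake bound argument \cite{L}. Fix $L\ge1$ with $2r^L<r^2(1-r)$. For
$\zeta\in\Lambda'$ and $t\in\Z$, let $s_t(\zeta)$ be the largest height of a
tree with times in $U$ whose leaves are points of $\Lambda'$ within distance
$r^t$ of $\zeta$. This is non-increasing in $t$, and lies between $0$ and
$\gamma'k$. So the set
\[
V(\zeta)=\{t\in U\::\:s_{t-1}(\zeta)>s_{t+L}(\zeta)\}
\]
has at most $\delta k$ elements, where $\delta=(L+1)\gamma'$.

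Let $\zeta,\zeta'\in\Lambda'$ satisfy $r^{t+1}<|\zeta-\zeta'|\le r^t$, and put
$s=\min\{s_{t+L}(\zeta),s_{t+L}(\zeta')\}$. Take one tree of height $s$ within
distance $r^{t+L}$ of each of the two points. By the choice of $L$, all their
times exceed $t$, and distances between leaves of different trees lie in
$[r^{t+2},r^{t-1}]$. By (\ref{E:inU}) we have $t\in U$. Joining the two trees
under a root with time $t$ gives a tree of height $s+1$, within distance
$r^{t-1}$ of both $\zeta$ and $\zeta'$. Therefore
\begin{equation}\label{E:drop}
t\in V(\zeta)\cup V(\zeta').
\end{equation}

For each $t$, colour periodically a grid of squares of side $r^{t+1}/2$, so that
any two points whose distance is in $(r^{t+1},r^t]$ get different colours. A
number of colours $C_2$ depending only on $r$ suffices. The third label consists
of $V(\zeta)$ and, for each $t\in V(\zeta)$, the colour of $\zeta$ in the $t$th
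colouring. By (\ref{E:drop}), distinct points of $\Lambda'$ have different third
labels. Since $|U|\le n_1k$, for $\delta<1$ we get
\[
|\Lambda'|\le\sum_{i\le\delta k}\binom{|U|}iC_2^i
\le\delta^{-\delta k}(1+C_2\delta)^{n_1k}
\le\exp\Big(\delta k\big(\log\tfrac1\delta+C_2n_1\big)\Big).
\]
The numbers $n_1$, $C_1$, $C_2$ and $L$ do not depend on $\gamma$. So the right
side is at most $e^{\epsilon k/2}$ when $\gamma$ is small enough, and the proof
is complete.
\end{proof}

\begin{thebibliography}{BFVZ}

\bibitem[B]{B} A.~Baker, Transcendental Number Theory. Cambridge University
Press, 1975.

\bibitem[BFVZ]{BFVZ} V.~Beresnevich, K.~Falconer, S.~Velani and
A.~Zafeiropoulos, Marstrand's theorem revisited: projecting sets of dimension
zero. arXiv:1703.08554.

\bibitem[BS]{BS} A.~Bufetov and B.~Solomyak, On the modulus of continuity for
spectral measures in substitution dynamics. Adv. Math. 260 (2014), 84--129.

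\bibitem[CF]{CF} R.~Coifman and C.~Fefferman, Weighted norm inequalities for
maximal functions and singular integrals. Studia Math. 51 (1974), 241--250.

\bibitem[DFW]{DFW} X.-R.~Dai, D.-J.~Feng and Y.~Wang, Refinable functions with
non-integer dilations. J. Funct. Anal. 250 (2007), 1--20.

\bibitem[E]{E} J.-H.~Evertse, On sums of $S$-units and linear recurrences.
Compositio Math. 53 (1984), 225--244.

\bibitem[FJ]{FJ} K.~Falconer and X.~Jin, Exact dimensionality and projections of
random self-similar measures and sets. J. Lond. Math. Soc. (2) 90 (2014),
388--412.

\bibitem[HS]{HS} M.~Hochman and P.~Shmerkin, Local entropy averages and
projections of fractal measures. Ann. of Math. (2) 175 (2012), 1001--1059.

\bibitem[JS1]{JS1} X.~Jin and T.~Sahlsten, Absolute continuity of projections
and dimension conservation for self-similar sets and measures. arXiv:2609.29301.

\bibitem[JS2]{JS2} X.~Jin and T.~Sahlsten, Diophantine conditions for absolute
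continuity of projections for self-similar measures. arXiv:2611.12607.

\bibitem[KK]{KK} S.~Kittle and C.~Kogler, On $L^p$ density of self-similar
measures and Bernoulli convolutions. arXiv:2611.17277.

\bibitem[KN]{KN} L.~Kuipers and H.~Niederreiter, Uniform Distribution of
Sequences. Wiley, 1974.

\bibitem[L]{L} N.~Littlestone, Learning quickly when irrelevant attributes
abound: a new linear-threshold algorithm. Machine Learning 2 (1988), 285--318.

\bibitem[M]{M} P.~Mattila, Geometry of Sets and Measures in Euclidean Spaces.
Cambridge University Press, 1995.

\bibitem[O]{O} OpenAI, Arithmetic classification and non-Pisot singularity for
Bernoulli convolutions. Preprint, 2026, available at github.com/openai/math.

\bibitem[PSS]{PSS} Y.~Peres, W.~Schlag and B.~Solomyak, Sixty years of Bernoulli
convolutions. In Fractal Geometry and Stochastics II, Birkh\"auser, 2000,
39--65.

\bibitem[PS]{PS} Y.~Peres and P.~Shmerkin, Resonance between Cantor sets.
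Ergodic Theory Dynam. Systems 29 (2009), 201--221.

\bibitem[R1]{R1} A.~Rapaport, A self-similar measure with dense rotations,
singular projections and discrete slices. arXiv:1703.09977.

\bibitem[R2]{R2} A.~Rapaport, On self-similar measures with absolutely
continuous projections and dimension conservation in each direction.
arXiv:1809.09923.

\bibitem[S]{S} P.~Shmerkin, On the exceptional set for absolute continuity of
Bernoulli convolutions. Geom. Funct. Anal. 24 (2014), 946--958.

\bibitem[SS]{SS} P.~Shmerkin and B.~Solomyak, Absolute continuity of
self-similar measures, their projections and convolutions. Trans. Amer. Math.
Soc. 368 (2016), 5125--5151.

\bibitem[VY]{VY} P.~Varj\'u and H.~Yu, Fourier decay of self-similar measures
and self-similar sets of uniqueness. Anal. PDE 15 (2022), 843--858.

\end{thebibliography}
\end{document}
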